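\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbf{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[The necessity of $L\log L$]{The necessity of $L\log L$ for weak-type (1,1) homogeneous convolution operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Seeger and Tao proved that a homogeneous singular integral is of weak-type $(1,1)$ when its kernel is $L\log L$ on the unit sphere. We prove the converse, on every homogeneous group, for every kernel which is bounded below on the sphere. It follows from a necessary condition valid for all integrable kernels. For odd kernels we show that no weaker condition on the distribution function suffices on $\R^n$, provided that one dilation exponent is the sum of two others.
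\end{abstract}

\maketitle

\section{Introduction}

Let $\HH$ be a homogeneous group with dilations $t\circ x$, homogeneous dimension $N$ and unit sphere $\Sigma$. A function $\Omega\in L^1(\Sigma)$ of mean zero determines a kernel and an operator
$$K(t\circ\theta)=t^{-N}\Omega(\theta),\qquad T_\Omega f(x)=\mathrm{p.v.}\int f(y)K(y^{-1}x)\,dy.$$

In \cite{tao} Tao asked how little one may assume about $\Omega$ if $T_\Omega$ is to be of weak-type $(1,1)$. He proved that $\Omega\in L\log L$ is enough, and that it also gives $L^p$ boundedness for $1<p<\infty$. In Euclidean space the weak-type bound is due to Seeger \cite{seeger}, following Christ and Rubio de Francia \cite{crf} and Hofmann \cite{hofmann}. The necessary conditions recorded in \cite{tao} are integrability, mean zero, and $L^2$ boundedness.

In the opposite direction a number of examples are known. The kernels of Weiss and Zygmund \cite{wz} lie just outside $L\log L$ and give operators unbounded on $L^2$. Those of Grafakos, Honz\'{\i}k and Ryabogin \cite{ghr} give operators bounded on $L^2$ but not on all $L^p$. Very recently Lai and Mi \cite{lm} found odd and even kernels in $H^1(S^{n-1})$ for which the weak-type bound fails, and Zheng and Jiang \cite{zj} found an odd one which also lies in $L(\log\log L)^\beta$ for all $\beta<1/2$.

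Our first result is a condition which every weak-type kernel must obey. We write $\|T\|$ for the weak-type $(1,1)$ constant of $T$.

\begin{theorem}\label{main}
Let $\Omega\in L^1(\Sigma)$ have mean zero. If $T_\Omega$ is of weak-type $(1,1)$, then
\begin{equation}\label{necessary}
\sup_{\lambda>0}\Big|\int_\Sigma\Omega\,\log\min(|\Omega|,\lambda)\,d\sigma\Big|\lesssim\|T_\Omega\|.
\end{equation}
The left-hand side is also finite if one only assumes that the truncated integrals defining $T_\Omega f$ converge locally in measure for each compactly supported $f\in L^1$.
\end{theorem}

If the negative part of $\Omega$ is in $L\log L$, then \eqref{necessary} and monotone convergence place the positive part there as well. Together with \cite{tao} this gives

\begin{corollary}\label{iff}
Let $\Omega\in L^1(\Sigma)$ have mean zero and be bounded below, or more generally have negative part in $L\log L$. Then $T_\Omega$ is of weak-type $(1,1)$ if and only if $\Omega\in L\log L$.
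\end{corollary}

In Euclidean space, Lai \cite{lai} has shown that the maximal truncation is of weak-type $(1,1)$ when $\Omega\in L\log L$. There the two conditions in the corollary are therefore also equivalent to the almost everywhere existence of the principal value for all compactly supported $f\in L^1$.

Any non-negative integrable function is the modulus of a mean zero function which is bounded below: give the large values a plus sign, and use the remaining signs to balance the mean. Thus \emph{every condition on $|\Omega|$ alone which guarantees the weak-type bound implies $L\log L$}, whether or not it is rearrangement invariant. For instance, the logarithmic conditions of Grafakos and Stefanov \cite{gs} do not guarantee it. Adding strong-type bounds to the hypotheses gains nothing in terms of size:

\begin{theorem}\label{strong}
Let $G\geq0$ be integrable on $\Sigma$ but not in $L\log L$. Then $G$ has a rearrangement $G'$ such that, if $\Omega$ is $G'$ minus its mean, $T_\Omega$ is bounded on $L^p$ for all $1<p<\infty$ and is not of weak-type $(1,1)$.
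\end{theorem}

For odd kernels \eqref{necessary} is vacuous, and on $\R^n$ the method of rotations gives $L^p$ bounds from integrability alone. Nevertheless the proof of Theorem \ref{main} can be adapted to them when the dilations have a resonance.

\begin{theorem}\label{odd}
Let $\HH$ be the abelian group $\R^n$, with dilations $t\circ x=(t^{\alpha_1}x_1,\ldots,t^{\alpha_n}x_n)$, and suppose that $\alpha_i+\alpha_j=\alpha_k$ for some distinct indices $i,j,k$. Let $G\geq0$ be integrable on $\Sigma$ but not in $L\log L$. Then there is an odd $\Omega$, with $|\Omega|$ a rearrangement of $G$, such that $T_\Omega$ is not of weak-type $(1,1)$.
\end{theorem}

This covers the parabolic dilations $(t,\ldots,t,t^2)$ and the dilations $(t,t^2,\ldots,t^n)$, for $n\geq3$. We do not treat odd kernels on other groups. In particular we have not been able to find the optimal size condition for odd kernels on isotropic Euclidean space, a question raised in \cite{zj}. We also remark that Corollary \ref{iff} has no analogue for the rough maximal operator, for which $L(\log L)^{1/2}$ suffices in the plane by Chen, Ji and Wang \cite{cjw}.

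Our method is to test $T_\Omega$ on a random collection of point masses. At a typical point the result is a sum of independent variables with weak $L^1$ tails. Such a sum concentrates near a \emph{truncated} mean, and this mean is essentially the integral in \eqref{necessary}. The use of random translates goes back to Stein \cite{stein61}, that of point masses to de Guzm\'an \cite{guzman}, and the truncation is the one in the classical weak law of large numbers. Corollary \ref{iff} parallels Stein's theorem \cite{stein69} that a function in $H^1$ is $L\log L$ where it is non-negative. Condition \eqref{necessary} is a weaker relative of the condition by which Davis \cite{davis} characterized rearrangements of $H^1$ functions. For odd kernels each point mass is replaced by a Cantor set with far fewer sums than differences; such digit constructions are standard in additive combinatorics, see \cite{hry}.

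\section{Notation}

All functions are real-valued. We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\leq CY$, where $C$ depends only on the group and its dilations. The indicator of $E$ is $\chi_E$, and $F_{\leq\lambda}=F\chi_{\{|F|\leq\lambda\}}$.

Our conventions on homogeneous groups are those of \cite{tao}; see also \cite{fs}. Thus $\HH$ is $\R^n$, $n\geq2$, with a polynomial group law, and Lebesgue measure is invariant under translations on either side and under inversion. The norm $\rho$ satisfies $\rho(t\circ x)=t\rho(x)$ and equals $1$ on the Euclidean sphere $\Sigma$. The measure $\sigma$ on $\Sigma$ is defined by
$$\int_\HH F=\int_\Sigma\int_0^\infty F(t\circ\theta)t^{N-1}\,dt\,d\sigma(\theta).$$
It is finite and non-atomic. A rearrangement of a function on $\Sigma$ is any function with the same distribution under $\sigma$.

We let $\|T\|$ be the least $A$ such that $|\{|Tf|>s\}|\leq A\|f\|_1/s$ for all $f\in C_0^\infty$ and $s>0$. Note that $\|T+T'\|\leq2\|T\|+2\|T'\|$. For $f\in C_0^\infty$ we have
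$$T_\Omega f(x)=\int_\Sigma\Omega(\theta)\int_0^\infty\big[f(x(t\circ\theta)^{-1})-f(x)\chi_{(0,1)}(t)\big]\frac{dt}t\,d\sigma(\theta),$$
and the inner integral is bounded in $\theta$ for each $x$. By Fatou's lemma, it follows that for mean zero kernels
\begin{equation}\label{lsc}
\|T_\Omega\|\leq\liminf_l\|T_{\Omega_l}\|\quad\text{whenever }\Omega_l\to\Omega\text{ weakly in }L^1(\Sigma).
\end{equation}

\section{Sampling and mixing}

The following lemma drives all three theorems.

\begin{lemma}\label{sample}
Let $a>0$, and suppose that $|\{|F|>s\}|\leq a/s$ for all $s>0$. Let $B,B'\subset\HH$ have finite positive measure, and let $\lambda|B|\geq4a$. Then there are points $y_1,\ldots,y_q\in B$ such that
$$\Big|\frac{|B|}q\sum_{j=1}^qF(y_j^{-1}x)-\int_BF_{\leq\lambda}(y^{-1}x)\,dy\Big|\leq8a$$
for all $x$ in a subset of $B'$ of measure at least $|B'|/2$.
\end{lemma}

\begin{proof}
Let $q$ be the integer part of $\lambda|B|/(4a)$, so that $q\geq\lambda|B|/(8a)$. Choose the $y_j$ independently and uniformly from $B$, and fix $x$. The map $y\mapsto y^{-1}x$ preserves measure, so the probability that $|F(y_j^{-1}x)|>\lambda$ for some $j$ is at most $qa/(\lambda|B|)\leq1/4$.

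Outside this event we may replace $F$ by $F_{\leq\lambda}$ in the sum. The resulting random variable has mean $\int_BF_{\leq\lambda}(y^{-1}x)\,dy$, and its variance is at most
$$\frac{|B|}q\int F_{\leq\lambda}^2\leq\frac{|B|}q\int_0^\lambda2s\cdot\frac as\,ds\leq16a^2.$$
By Chebyshev's inequality it is within $8a$ of its mean with probability at least $3/4$. Hence the desired inequality holds at each $x$ with probability at least $1/2$, and the claim follows from Fubini's theorem.
\end{proof}

To use the lemma we need to apply our operators to point masses. Suppose $Tf=f*k$ off the support of $f$, where $k$ is locally integrable away from the origin. Let $\nu$ be a finitely supported probability measure, and $\phi_\eps\geq0$ a smooth approximate identity with shrinking supports. Then
\begin{equation}\label{point}
T(\nu*\phi_\eps)\to\nu*k\quad\text{locally in measure},
\end{equation}
since the convergence holds in $L^1$ on compact sets which avoid the support of $\nu$. By Fatou's lemma, any uniform bound on $|\{x\in E:|T(\nu*\phi_\eps)|>s\}|$ is inherited by $\nu*k$.

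We shall also need a standard way of producing rearrangements.

\begin{lemma}\label{mix}
Let $h$ be a bounded function on a set $R\subset\Sigma$ of positive measure, with mean $\bar h$ on $R$. Then there are rearrangements $h_l$ of $h$ on $R$ such that $\int_Rh_l\psi\,d\sigma\to\bar h\int_R\psi\,d\sigma$ for every $\psi\in L^1(\Sigma)$.
\end{lemma}

\begin{proof}
Partition $R$ into finitely many sets of diameter at most $1/l$. On each of these, let $h_l$ have the same normalized distribution as $h$ has on $R$. The convergence is clear for continuous $\psi$, and the general case follows by density.
\end{proof}

\section{Proof of Theorem \ref{main}. The truncated mean of the kernel.}

We may assume $\Omega\neq0$. In polar coordinates one computes that
\begin{equation}\label{level}
|\{|K|>s\}|=a/s,\qquad a=\|\Omega\|_1/N.
\end{equation}
Let $B'=\{\rho<1\}$, and let $B=\{\rho<C\}$ with $C$ so large that $xz^{-1}\in B$ for all $x,z\in B'$.

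We claim that under either hypothesis of the theorem there is a finite $M$ with
\begin{equation}\label{local}
|\{x\in B':|T_\Omega f(x)|>M\|f\|_1\}|\leq|B'|/4\quad\text{for all }f\in C_0^\infty(B).
\end{equation}
Under the first hypothesis we take $M=4\|T_\Omega\|/|B'|$; in this case we also have $a\leq\|T_\Omega\|$, by \eqref{level} and \eqref{point} for a single point mass. Under the second, the truncations of $T_\Omega$ to $\rho>1/l$ are continuous maps from $L^1(B)$ to the space of measurable functions on $B'$ with convergence in measure. They converge at every $f$, so they are equicontinuous by the Banach--Steinhaus theorem. This again gives \eqref{local}.

It therefore suffices to bound the left-hand side of \eqref{necessary} by $O(M+a)$. We have $|K(t\circ\theta)|\leq\lambda$ exactly when $t^N\geq|\Omega(\theta)|/\lambda$. Since $\Omega$ has mean zero,
\begin{equation}\label{mean}
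\int_{B'}K_{\leq\lambda}=\frac1N\int_\Sigma\Omega\log^+\frac\lambda{|\Omega|}\,d\sigma=-\frac1N\int_\Sigma\Omega\log\min(|\Omega|,\lambda)\,d\sigma.
\end{equation}
If $\lambda|B|<4a$, this is trivially $O(a)$.

Otherwise, apply Lemma \ref{sample} with $F=K$, and let $\nu=\frac1q\sum_j\delta_{y_j}$. By \eqref{local} and \eqref{point}, we have $|\nu*K|\leq M$ on three quarters of $B'$. At some $x\in B'$ both this bound and the conclusion of the lemma hold, and so
$$\Big|\int_BK_{\leq\lambda}(y^{-1}x)\,dy\Big|\leq M|B|+8a.$$
The set $\{y^{-1}x:y\in B\}$ contains $B'$ and lies in a fixed ball $\{\rho<C'\}$. The last integral thus differs from \eqref{mean} by at most $\|\Omega\|_1\log C'\lesssim a$. This proves Theorem \ref{main}.

\section{Proof of Theorem \ref{strong}. Weakly convergent kernels.}

By Corollary \ref{iff}, every rearrangement of $G$ leads to an operator which is not of weak-type $(1,1)$. We only need to find one which gives the $L^p$ bounds. The point is that, unlike \eqref{necessary}, these bounds improve when the level sets of the kernel are spread out evenly.

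\begin{lemma}\label{weak}
Let $\Omega_l$ be uniformly bounded mean zero functions which tend weakly to zero. Then the norm of $T_{\Omega_l}$ on $L^p$ tends to zero, for each $1<p<\infty$.
\end{lemma}

\begin{proof}
We use two estimates from \cite[Proposition 4.1 and the rest of Section 4]{tao}. Decompose the kernel smoothly into dyadic pieces $K^{(j)}$ supported on $\rho\sim2^j$, which are $L^1$-normalized dilates of each other, and put $U_jf=f*K^{(j)}$. There are compactly supported $C^1$ functions $\Psi_k$ with $f=\sum_kf*\Psi_k$ in $L^2$, and a constant $\eps>0$, such that for bounded mean zero $\Omega$
\begin{align*}
\|(U_0f)*\Psi_k\|_2&\lesssim2^{-\eps|k|}\|\Omega\|_\infty\|f\|_2,\\
\|U_jU_{j'}^*\|_{2\to2}+\|U_j^*U_{j'}\|_{2\to2}&\lesssim2^{-\eps|j-j'|}\|\Omega\|_\infty^2.
\end{align*}

Take $\Omega=\Omega_l$ and let $l\to\infty$. For fixed $k$ the functions $K^{(0)}*\Psi_k$ are uniformly bounded, have a common compact support, and tend pointwise to zero. Hence they tend to zero in $L^1$. Summing in $k$ by the first estimate and dominated convergence, we see that $\|U_j\|_{2\to2}=\|U_0\|_{2\to2}\to0$. The second estimate, the Cotlar--Stein lemma and dominated convergence now give the claim for $p=2$. The other cases follow by interpolation with the $L^p$ bounds of \cite{tao}, which are uniform in $l$.
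\end{proof}

Choose $k_0\geq1$ with $\sigma\{G>2^{k_0}\}\leq\sigma(\Sigma)/2$. For $k\geq k_0$ we construct, in turn, disjointly supported rearrangements $h_k$ of $G\chi_{\{2^k<G\leq2^{k+1}\}}$. Let $R_k$ be the set where all earlier $h_j$ vanish. Its measure is at least $\sigma(\Sigma)/2$, and is large enough to accommodate $h_k$. By Lemmas \ref{mix} and \ref{weak} we may choose $h_k$ on $R_k$ so that the kernel
$$\Omega_k=h_k-a_k\chi_{R_k},\qquad a_k=\|h_k\|_1/\sigma(R_k),$$
gives an operator of norm at most $2^{-k}$ on $L^{1+1/k}$ and $L^{k+1}$, and hence on all $L^p$ in between.

Finally, place a rearrangement of the remaining part of $G$ on $\bigcap_kR_k$, and let $G'$ be the sum of all the pieces. Since $\sum a_k<\infty$, the function $\Omega$ is the $L^1$-convergent sum $\sum\Omega_k$ plus a bounded mean zero function. Thus $T_\Omega$ is bounded on every $L^p$, $1<p<\infty$, and Theorem \ref{strong} follows.

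\section{Proof of Theorem \ref{odd}. Reduction to a model kernel.}

Relabelling the coordinates and replacing $t$ by a power of $t$, we may assume that
$$\alpha_1=1,\qquad\alpha_2=b,\qquad\alpha_3=b+1$$
for some $b>0$. An odd $\Omega$ is determined by its values on the hemisphere $\Sigma_+=\{x\in\Sigma:x_1>0\}$. We identify $\theta=(\theta_2,\ldots,\theta_n)\in\R^{n-1}$ with the point of $\Sigma_+$ on the dilation orbit of $(1,\theta)$. Then $d\sigma=\rho(1,\theta)^{-N}d\theta$, which is comparable to $d\theta$ on bounded sets, and
\begin{equation}\label{rotations}
T_\Omega f(x)=\int_{\Sigma_+}\Omega(\theta)\int_0^\infty\big[f(x-t\circ(1,\theta))-f(x+t\circ(1,\theta))\big]\frac{dt}t\,d\sigma(\theta).
\end{equation}

For $i\geq1$ put
$$m_i=200^i,\qquad\delta_i=16^{-2m_i},\qquad P_i=\Big\{\sum_{m_i<l\leq2m_i}d_l16^{-l}:d_l\in\{0,1,3,7\}\Big\}.$$
The set $P_i$ consists of $4^{m_i}$ multiples of $\delta_i$ in $[0,\sqrt{\delta_i}/2]$. Define the disjoint sets
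$$E_i=\{\theta:\ \theta_2\in P_i+[0,\delta_i),\ \ \delta_i^2\leq\theta_3-1<2\delta_i^2,\ \ \theta_4,\ldots,\theta_n\in[0,1]\},$$
so that $\sigma(E_i)\sim4^{m_i}\delta_i^3=2^{-22m_i}$.

\begin{proposition}\label{model}
There are constants $c_0>0$ and $i_0$ with the following property. Let $c_i\geq0$, $i\geq i_0$, be a finitely supported sequence with $\sum c_i\leq c_0$. Let $\Omega$ be the odd function which equals $\sum_ic_i\chi_{E_i}/\sigma(E_i)$ on $\Sigma_+$. Then
$$\sum_ic_im_i\lesssim1+\|T_\Omega\|.$$
\end{proposition}

The proof occupies the remaining sections. We first deduce Theorem \ref{odd}.

Suppose that the theorem fails for some $G$. Let $\tau$ be the measure on $(0,\infty)$ given by $\tau(U)=\frac12\sigma\{G\in U\}$. Let $X$ be the set of $\Omega\in L^1(\Sigma_+)$, always extended to be odd, such that
$$\sigma\{\theta\in\Sigma_+:|\Omega(\theta)|\in U\}\leq\tau(U)\quad\text{for all Borel }U\subset(0,\infty).$$
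Testing against continuous functions compactly supported in $(0,\infty)$, we see that $X$ is closed in $L^1(\Sigma_+)$. Given $\Omega\in X$, we can find $\Omega'$ supported on $\{\Omega=0\}$ such that $|\Omega+\Omega'|=|\Omega-\Omega'|$ is a rearrangement of $G$. Hence $\|T_\Omega\|$ is finite for all $\Omega\in X$. By \eqref{lsc} and the Baire category theorem, there are $\Omega_0\in X$, $\eta>0$ and $M<\infty$ such that $\|T_\Omega\|\leq M$ for all $\Omega\in X$ within distance $\eta$ of $\Omega_0$.

Let $t_0$ be large, and suppose that all the non-zero values of $\Omega\in X$ exceed $t_0$ in modulus. Put $\Omega_1=\Omega_0\chi_{\{|\Omega_0|\leq t_0,\ \Omega=0\}}$. Both $\Omega_1$ and $\Omega_1+\Omega$ belong to $X$. On $\Sigma_+$ we have $\|\Omega\|_1\leq\int_{t>t_0}t\,d\tau$ and $\sigma\{\Omega\neq0\}\leq\tau((t_0,\infty))$. Thus both functions are within $\eta$ of $\Omega_0$ once $t_0$ is large enough, independently of $\Omega$. We conclude that
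\begin{equation}\label{tail}
\|T_\Omega\|\leq4M\quad\text{for all such }\Omega.
\end{equation}

Now let $U_i=(2^{23m_i},2^{23m_{i+1}}]$ and $c_i=\int_{U_i}t\,d\tau$. Choose $i_1\geq i_0$ so large that $2^{23m_{i_1}}\geq t_0$, that $\sum_{i\geq i_1}c_i\leq c_0$, and that
$$\tau(U_i)\leq2^{-23m_i}\|G\|_1\leq\sigma(E_i)\quad\text{for }i\geq i_1.$$
Fix $i_2\geq i_1$. For $i_1\leq i\leq i_2$, place on $E_i$ a non-negative function whose non-zero values have distribution $\tau|_{U_i}$. The sum of these functions obeys \eqref{tail}, however each is rearranged within $E_i$. By Lemma \ref{mix} and \eqref{lsc}, the same bound holds for $\sum_{i_1\leq i\leq i_2}c_i\chi_{E_i}/\sigma(E_i)$. Applying Proposition \ref{model} and letting $i_2\to\infty$, we obtain $\sum c_im_i<\infty$. But $\log t\lesssim m_i$ on $U_i$, so $G\in L\log L$, a contradiction.

\section{Proof of Theorem \ref{odd} continued. Transference to the plane.}

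We begin the proof of Proposition \ref{model}. We may assume that $0<\|T_\Omega\|<\infty$ and that $c=\sum c_i\leq c_0\leq1$. From now on $i$ ranges over the finitely many indices with $c_i>0$.

An odd kernel has no truncated mean, since its positive and negative parts have the same distribution. We shall destroy this symmetry by convolving with a suitable measure $\nu$. After a projection to the plane the dilation orbits become the curves
$$\gamma_\theta(t)=(t,\ \theta_3t^{b+1}+\theta_2t^b).$$
Because the two exponents differ by one, a small horizontal translation of $\gamma_\theta$ has almost the same effect as a change in $\theta_2$. For the reflected curve $-\gamma_\theta$ the change has the opposite sign. So one half of the kernel will be governed by the sums of $P_i$, and the other by the differences.

We first carry out the projection. Write points of $\R^2$ as $(u,s)$, and let $\pi(x)=(x_1,x_2+x_3)$, so that $\pi(t\circ(1,\theta))=\gamma_\theta(t)$. Let $T'$ be the operator on $\R^2$ obtained from \eqref{rotations} by putting $\gamma_\theta(t)$ in place of $t\circ(1,\theta)$. The usual transference argument gives
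\begin{equation}\label{transfer}
\|T'\|\leq a:=3^{n-2}\|T_\Omega\|.
\end{equation}
Indeed, let $z=(x_2,x_4,\ldots,x_n)$, so that $x\mapsto(\pi(x),z)$ preserves measure. Given $h\in C_0^\infty(\R^2)$, let $f(x)=h(\pi(x))\psi(z)$, where $0\leq\psi\leq1$ is smooth, equals $1$ on $[-2L,2L]^{n-2}$ and vanishes outside $[-3L,3L]^{n-2}$. If $|x_1|\leq R$, only a bounded range of $t$ contributes to \eqref{rotations}. Hence for large $L$ we have $T_\Omega f(x)=T'h(\pi(x))$ whenever $|x_1|\leq R$ and $z\in[-L,L]^{n-2}$. Applying the weak-type bound to $f$ and letting $R\to\infty$ proves \eqref{transfer}.

For $p'\in P_i$, define the non-negative function $k_{i,p'}$ on $\{u>0\}$ by
$$\int k_{i,p'}h=\frac{c_i}{\sigma(E_i)}\int_{\theta\in E_i:\ \theta_2\in p'+[0,\delta_i)}\int_0^\infty h(\gamma_\theta(t))\frac{dt}t\,d\sigma(\theta),$$
and let $k_i=\sum_{p'}k_{i,p'}$. Changing variables from $\theta_2$ to $s$, with Jacobian $u^b$, and integrating out the other coordinates of $\theta$, we find
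\begin{equation}\label{size}
k_i(u,s)\lesssim c_i4^{-m_i}\delta_i^{-1}u^{-b-1}.
\end{equation}
Also
\begin{equation}\label{mass}
\int k_i(u,s)\,ds=\frac{c_i}u,\qquad\int k_{i,p'}(u,s)\,ds\lesssim\frac{c_i4^{-m_i}}u.
\end{equation}
The kernel of $T'$ is $k(x)=\sum_i(k_i(x)-k_i(-x))$. It is supported in $|s|\leq2|u|^{b+1}+|u|^b$, and is locally integrable away from the origin.

Let $\nu_i$ be the uniform probability measure on $\{(-p/(b+1),0):p\in P_i\}$, and let $\nu$ be the convolution of all the $\nu_i$. It is supported in $[-1,0]\times\{0\}$. Denoting reflection through the origin by a tilde, put
$$F=\nu*k,\qquad F^+=\sum_i\nu*(k_i\chi_{u>2}),\qquad F^-=\sum_i\tilde\nu*(k_i\chi_{u>2}).$$
The functions $F^\pm$ are non-negative and supported in $u\geq1$. Outside a set of measure $O(1)$ we have $F(x)=F^+(x)-F^-(-x)$.

By \eqref{transfer} and \eqref{point}, every average $F'$ of finitely many translates of $F$, including $F$ itself, obeys $|\{|F'|>\lambda\}|\leq a/\lambda$ for all $\lambda>0$. We apply Lemma \ref{sample} in $\R^2$ with $\lambda=1$, $B'=[-R,R]\times[-L,L]$ and $B=2B'$, where $R$ is large and $L$ is large depending on $R$. The first term in the lemma exceeds $16a$ in modulus on a set of measure at most $|B|/16=|B'|/4$. Hence for some $x\in B'$
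$$\Big|\int_{x-B}F_{\leq1}\Big|\leq24a.$$
By the choice of $L$, the domain of integration may be replaced by a strip $-R_-\leq u\leq R_+$ with $R\leq R_\pm\leq3R$. Therefore
$$\int_{u\leq R_+}F^+_{\leq1}-\int_{u\leq R_-}F^-_{\leq1}=O(a+1).$$
On the other hand, \eqref{mass} gives $\int_{u\leq R_\pm}F^\pm=c\log R+O(1)$, and \eqref{size} gives $F^\pm\leq1$ for $u\geq R$ if $R$ is large. Subtracting, we arrive at
\begin{equation}\label{balance}
\int_{F^+>1}F^+-\int_{F^->1}F^-=O(a+1).
\end{equation}
We shall bound the first integral from below and the second from above.

\section{Proof of Theorem \ref{odd} continued. The sums.}

Define the two radii
$$r_i^+=(256/10.5)^{m_i/(b+1)},\qquad r_i^-=(256/11)^{m_i/(b+1)}.$$
If $i_0$ is large then $2\leq r_i^-\leq r_i^+\leq\delta_i^{-1}$. In this section we show that
\begin{equation}\label{lower}
\int_{F^+>1}F^+\geq\sum_ic_i\log r_i^+-O(1).
\end{equation}

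For $u>0$ let $w(u,s)=su^{-b}-u$. This coordinate records the combined effect of a translation and of $\theta_2$.

\begin{lemma}\label{taylor}
If $\theta\in E_i$, $2\leq t\leq\delta_i^{-1}$ and $|p|\leq\sqrt{\delta_i}$, then
$$w\big(\gamma_\theta(t)-(p/(b+1),0)\big)=\theta_2+p+O(\delta_i).$$
\end{lemma}

\begin{proof}
The first coordinate of the point is $u=t-p/(b+1)\geq1$. By Taylor's theorem,
$$t^{b+1}u^{-b}=u+p+O(p^2),\qquad t^bu^{-b}=1+O(|p|).$$
Multiply these by $\theta_3$ and $\theta_2$ respectively, and add. Since $|\theta_3-1|u\lesssim\delta_i$ and $0\leq\theta_2\leq\sqrt{\delta_i}$, all errors are $O(\delta_i)$.
\end{proof}

Let $S_i$ be the set where $\nu*(k_i\chi_{2<u\leq r_i^+})$ is positive. To estimate $|S_i|$, we first convolve only with the $\nu_l$ for which $l\geq i$. Since $\sum_{l>i}\sqrt{\delta_l}\leq\delta_i$, the translations which occur have $p\in P_i+[0,\delta_i]$. By Lemma \ref{taylor}, the resulting function is supported where $1\leq u\leq r_i^+$ and $w$ is within $O(\delta_i)$ of $P_i+P_i$.

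Four digits have at most ten pairwise sums, so $P_i+P_i$ has at most $10^{m_i}$ elements. As $ds=u^b\,dw$ and $\delta_i=256^{-m_i}$, this support has measure
$$O\big(10^{m_i}\delta_i(r_i^+)^{b+1}\big)=O\big((10/10.5)^{m_i}\big).$$
The $\nu_l$ with $l<i$ produce at most $4^{m_i/199}\leq1.01^{m_i}$ translates of it. Thus $|S_i|\lesssim(10.1/10.5)^{m_i}$, and $S=\bigcup S_i$ has measure $O(1)$. By \eqref{mass},
$$\int_{F^+>1}F^+\geq\int_SF^+-|S|\geq\sum_ic_i\log(r_i^+/2)-O(1),$$
which is \eqref{lower}.

\section{Proof of Theorem \ref{odd} continued. The differences.}

We now show that, if $c_0$ is small enough,
\begin{equation}\label{upper}
\int_{F^->1}F^-\leq\frac{100}{99}\sum_ic_i\log r_i^-+O(1).
\end{equation}
It suffices to find $H_i\geq0$ with
\begin{equation}\label{split}
\tilde\nu_i*(k_i\chi_{u>2})\leq H_i+Cc_i,\qquad\int H_i\leq c_i\log r_i^-+Cc_i.
\end{equation}
Indeed, convolution with the remaining probability measures $\tilde\nu_l$ preserves both bounds. Summing in $i$ and taking $Cc_0\leq1/100$, we get $F^-\leq H+1/100$, where $H\geq0$ and $\int H\leq\sum c_i\log r_i^-+O(1)$. On $\{F^->1\}$ we then have $H\geq\frac{99}{100}F^-$, and \eqref{upper} follows.

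Fix $i$, and write $m=m_i$, $\delta=\delta_i$. The part of $k_i$ with $2<u\leq r_i^-$ has mass at most $c_i\log r_i^-$, and we put its contribution into $H_i$. The part with $u>\delta^{-1}$ is $O(c_i)$ by \eqref{size}. What remains of the left-hand side of \eqref{split} is $\sum_{p,p'\in P_i}g_{p,p'}$, where $g_{p,p'}$ is the translate of
$$4^{-m}k_{i,p'}\chi_{r_i^-<u\leq\delta^{-1}}$$
by $(p/(b+1),0)$. From \eqref{size} and \eqref{mass},
\begin{equation}\label{pair}
\|g_{p,p'}\|_\infty\lesssim c_i(11/16)^m,\qquad\|g_{p,p'}\|_1\lesssim c_im16^{-m}.
\end{equation}
By Lemma \ref{taylor}, applied with $-p$, the function $g_{p,p'}$ is supported where $w=p'-p+O(\delta)$.

The number $p'-p$ determines the differences of the corresponding digits, because these lie in $[-7,7]$ and the base is $16$. Each non-zero difference of two elements of $\{0,1,3,7\}$ arises in exactly one way, while zero arises in four ways. So if $p$ and $p'$ agree in exactly $z$ of their $m$ digits, then $p'-p$ determines $z$, and has exactly $4^z$ representations as a difference from $P_i$.

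Call the pair \emph{typical} if $z\leq0.27m$. In that case $4^z\leq(16/11)^m$. The differences are multiples of $\delta$, so only $O(1)$ of them contribute at any given point. By the first bound in \eqref{pair}, the typical pairs sum pointwise to $O(c_i)$.

For a pair chosen at random, $z$ is binomial with mean $m/4$. By Chebyshev's inequality there are $O(16^m/m)$ atypical pairs. By the second bound in \eqref{pair} their total mass is $O(c_i)$, and we put them into $H_i$. This proves \eqref{split}, and with it \eqref{upper}.

Finally,
$$\log\frac{256}{10.5}>3.19,\qquad\frac{100}{99}\log\frac{256}{11}<3.18.$$
Inserting \eqref{lower} and \eqref{upper} into \eqref{balance}, we obtain
$$\frac1{100(b+1)}\sum_ic_im_i\lesssim a+1.$$
By \eqref{transfer} this is Proposition \ref{model}, and Theorem \ref{odd} is proved. \qed

\begin{thebibliography}{99}

\bibitem{cjw} Y. Chen, Z. Ji, X. Wang, \emph{An answer to Stein's open problem on weak $(1,1)$ bounds for rough maximal operators}, arXiv:2612.23352.

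\bibitem{crf} M. Christ, J. L. Rubio de Francia, \emph{Weak type $(1,1)$ bounds for rough operators II}, Invent. Math. 93 (1988), 225--237.

\bibitem{davis} B. Davis, \emph{Hardy spaces and rearrangements}, Trans. Amer. Math. Soc. 261 (1980), 211--233.

\bibitem{fs} G. B. Folland, E. M. Stein, \emph{Hardy spaces on homogeneous groups}, Princeton University Press, 1982.

\bibitem{ghr} L. Grafakos, P. Honz\'{\i}k, D. Ryabogin, \emph{On the $p$-independence boundedness property of Calder\'on--Zygmund theory}, J. Reine Angew. Math. 602 (2007), 227--234.

\bibitem{gs} L. Grafakos, A. Stefanov, \emph{$L^p$ bounds for singular integrals and maximal singular integrals with rough kernels}, Indiana Univ. Math. J. 47 (1998), 455--469.

\bibitem{guzman} M. de Guzm\'an, \emph{Real variable methods in Fourier analysis}, North-Holland, 1981.

\bibitem{hry} F. Hennecart, G. Robert, A. Yudin, \emph{On the number of sums and differences}, Ast\'erisque 258 (1999), 173--178.

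\bibitem{hofmann} S. Hofmann, \emph{Weak $(1,1)$ boundedness of singular integrals with nonsmooth kernel}, Proc. Amer. Math. Soc. 103 (1988), 260--264.

\bibitem{lai} X. Lai, \emph{Weak $(1,1)$ estimate for maximal truncated rough singular integral operator}, preprint, 2025.

\bibitem{lm} Lai and Mi, \emph{Failure of weak type $(1,1)$ for singular integrals with spherical Hardy space kernels}, arXiv:2612.26358.

\bibitem{seeger} A. Seeger, \emph{Singular integral operators with rough convolution kernels}, J. Amer. Math. Soc. 9 (1996), 95--105.

\bibitem{stein61} E. M. Stein, \emph{On limits of sequences of operators}, Ann. of Math. 74 (1961), 140--170.

\bibitem{stein69} E. M. Stein, \emph{Note on the class $L\log L$}, Studia Math. 32 (1969), 305--310.

\bibitem{tao} T. Tao, \emph{The weak-type $(1,1)$ of $L\log L$ homogeneous convolution operators}, Indiana Univ. Math. J. 48 (1999), 1547--1584.

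\bibitem{wz} M. Weiss, A. Zygmund, \emph{An example in the theory of singular integrals}, Studia Math. 26 (1965), 101--111.

\bibitem{zj} D. Zheng, J. Jiang, \emph{Weak type $(1,1)$ counterexamples for singular integrals with odd kernels in $H^1\cap L(\log\log L)^\beta$}, arXiv:2612.27935.

\end{thebibliography}

\end{document}
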